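\documentclass[a4paper,10pt]{scrartcl}
\KOMAoptions{parskip=half}
\usepackage[english]{babel}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\skal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{Id}

\begin{document}

\title{A Stable Structure Theorem for\\ Almost Idempotent Quantum Markov Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

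\begin{abstract}
We prove that the structure theorem for idempotent Markov operators is stable on every von Neumann algebra. If $\norm{T^2-T}_{\mathrm{cb}}\le\eta$, then $T$ factors through a von Neumann algebra by two Markov operators whose product in the other order is the identity, both up to an error $C\eta$. The constant is universal and the linear order is optimal. For matrix algebras this is a theorem of Kitaev. Our approach also shows that approximate W$^*$-algebras are close to genuine ones, and that $T$ is close to a corner of a normal conditional expectation.
\end{abstract}

\section{Introduction}

This paper deals with quantum Markov operators whose second application changes little. If a Markov operator $P$ on a von Neumann algebra $\cA$ is exactly idempotent, its range is an algebra for the Choi-Effros product \cite{ce}. G\"artner and K\"ummerer classified these operators and identified the product concretely \cite[Thm.\,7.1, Cor.\,7.2]{gk}. Their theorem amounts to a factorization $P=\Delta\Upsilon$ through a von Neumann algebra $\cN$, with $\Upsilon\Delta=\id_\cN$. Its proof uses the supports of stationary states, and these are not stable under perturbation.

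We replace the hypothesis of idempotency by an error term. For \emph{every} Markov operator $T$ on \emph{every} von Neumann algebra $\cA$ we find a von Neumann algebra $\cN$ and Markov operators $\Delta:\cN\to\cA$ and $\Upsilon:\cA\to\cN$ with
\[
 \norm{\Delta\Upsilon-T}_{\mathrm{cb}},\ \norm{\Upsilon\Delta-\id_\cN}_{\mathrm{cb}}\;\le\;C\,\norm{T^2-T}_{\mathrm{cb}},
\]
where $C$ is universal (Theorem~\ref{thm:main}). Up to the value of $C$ this cannot be improved.

The closest earlier result is due to Kitaev, who obtained such a factorization for $\cA=M_n$ with a constant independent of $n$ \cite[Thm.\,12.3]{kit}. He constructs matrix units one at a time, starting from projections supplied by the Lefschetz-Hopf theorem, so that finite dimension is essential. Li, Lin, and Ragone \cite{llr} showed that on $M_n$ one can even find a nearby idempotent Markov operator if the number of eigenvalues near $1$ is bounded, and that this fails without such a bound. In general an approximate factorization is therefore the appropriate form of the structure theorem. We know of no earlier version for infinite dimensional algebras, not even for $\cB(\ell^2)$.

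Our proof corrects the product by a cohomological iteration of the kind used in \cite{joh} and \cite{rt}. Kitaev discusses this route in \cite[Sect.\,2]{kit} and sets it aside, because the natural approximate diagonals have errors that grow with the dimension. We use instead the averaging by which Christensen and Sinclair treat completely bounded cohomology (cf.\ \cite{cs}, \cite{ss}). The main new point is that this averaging survives in an algebra which is only approximately associative. The reason is a recurrence property: whatever one inner Markov operator moves can be brought back by another. A second averaging argument restores complete positivity, without any assumption of injectivity.

Section~\ref{sec:prelim} fixes notation and recalls the idempotent case. Section~\ref{sec:product} introduces the approximate Choi-Effros product. The recurrence property is established in Section~\ref{sec:recovery}. In Section~\ref{sec:rigid} we deduce that approximate W$^*$-algebras are close to von Neumann algebras, and in Section~\ref{sec:pos} we correct positivity. Section~\ref{sec:main} contains the structure theorem and its consequences.

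\section{Notation and Preliminaries}\label{sec:prelim}

No separability is assumed. A \emph{Markov operator} is a normal unital completely positive map between von Neumann algebras. Linear maps act on matrices entrywise, and \emph{the norm of a linear map is always its completely bounded norm}. A map $u$ is \emph{hermitian} if $u(a^*)=u(a)^*$. Closures of sets of maps refer to the pointwise weak* topology, in which closed balls are compact. We write $O(\eta)$ for a term of norm at most $C\eta$ with a universal $C$. A parameter is \emph{small} if it lies below a universal threshold. We put $|x|^2:=x^*x$.

Columns have finite length, and a column $e$ is \emph{isometric} if $e^*e=1$. For columns $e=(e_\alpha)$ and $c=(c_i)$ we denote by $e\cdot c$ the column $(e_\alpha c_i)$; single elements count as columns of length one. We set $\Theta_e(a):=\sum_\alpha e_\alpha^*ae_\alpha$, so that $\Theta_{e\cdot c}=\Theta_c\Theta_e$. In expressions such as $ye^*$, $eye^*$, or $e^*be$, with matrices $y$ and $b$, the column $e$ stands for $1_k\otimes e$ with the appropriate $k$. If $f,d,c$ are isometric columns, $e=f\cdot d$, and $f'=e\cdot c$, then $dd^*\le1$ gives
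\begin{equation}\label{eq:tele}
 e(1-cc^*)e^*\;\le\; ff^*\otimes1-f'f'^*.
\end{equation}

We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:witt} For a completely bounded hermitian map $u:\cA\to\cB(H)$ there is a completely positive $\psi:\cA\to\cB(H)$ with $\norm\psi\le\norm u$ such that $\psi\pm u$ are completely positive (Wittstock; see \cite[Ch.\,8]{pau}).
\item\label{F:ptak} If all self-adjoint elements of a unital Banach *-algebra have real spectrum, then $x\mapsto r(x^*x)^{1/2}$ is a C$^*$-seminorm, where $r$ is the spectral radius \cite{ptak}.
\item\label{F:normal} A completely positive map $u$ between von Neumann algebras is the sum of a normal and a singular completely positive map. The singular part has norm at most $\norm{u-u_0}$ for every normal $u_0$ (cf.\ \cite[Ch.\,III]{tak}).
\item\label{F:std} In the standard form, every positive normal functional $\omega$ is the vector functional of a unique vector $\xi_\omega=J\xi_\omega$ in the positive cone, and $\norm{\xi_\omega-\xi_\varphi}^2\le\norm{\omega-\varphi}$ \cite{haa}. We write $\omega_\xi$ for the vector functional of $\xi$.
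\end{enumerate}

\subsection*{The Idempotent Case}

Let $P=P^2$ be a Markov operator on $\cA$ and let $p$ be the supremum of the supports of its stationary normal states. By \cite[Thm.\,7.1]{gk},
\[
 P(x)=Q(pxp)+S(Q(pxp)),
\]
where $Q$ is a faithful normal conditional expectation on $p\cA p$ and $S:Q(p\cA p)\to p^\perp\cA p^\perp$ is a Markov operator (absent if $p=1$). With $\cN:=Q(p\cA p)$, $\Upsilon(x):=Q(pxp)$, and $\Delta(x):=x+S(x)$ we have
\[
 \Delta\Upsilon=P,\qquad \Upsilon\Delta=\id_\cN,\qquad P(\Delta(x)\Delta(y))=\Delta(xy).
\]
We shall extend these three identities to arbitrary Markov operators.

\section{The Approximate Choi-Effros Product}\label{sec:product}

The following notion is a weak* version of Kitaev's extended $\eps$-C$^*$-algebras.

\begin{defn}
An \emph{$\eps$-algebra} is a dual operator space $X$ with a separately weak* continuous bilinear product, a weak* continuous involution satisfying $(xy)^*=y^*x^*$, and a unit $1=1^*$ of norm one, such that for all matrices over $X$ of compatible sizes
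\begin{gather*}
 \norm{x^*}=\norm x,\qquad \norm{xy}\le(1+\eps)\norm x\norm y,\qquad \norm{x^*x}\ge(1-\eps)\norm x^2,\\
 \norm{(xy)z-x(yz)}\le\eps\norm x\norm y\norm z .
\end{gather*}
\end{defn}

If $X$ is an $\eps$-algebra, then so is $M_k(X)$. The next result is contained in \cite[Thm.\,12.1]{kit} for $\cA=\cB(H)$. We give a proof for general $\cA$.

\begin{prop}\label{prop:ce}
Let $T$ be a Markov operator on $\cA$ with $\norm{T^2-T}\le\eta$ small. There is a normal unital hermitian idempotent $P=T+O(\eta)$ such that $X:=P(\cA)$ is an $O(\eta)$-algebra for the product $x\diamond y:=P(xy)$. Moreover, for contractive matrices $x,y,z$ over $X$,
\begin{equation}\label{eq:triple}
 T(xyz)=(x\diamond y)\diamond z+O(\eta).
\end{equation}
\end{prop}

\begin{proof}
Since $(2T-\id)^2=\id-4(T-T^2)$, the binomial series defines an idempotent
\[
 P:=\tfrac12\bigl(\id+(2T-\id)(\id-4(T-T^2))^{-1/2}\bigr)=T+O(\eta),
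\]
which is normal, unital, and hermitian. Its range is a weak* closed operator system. The estimates below apply equally to $\id_k\otimes T$, so we consider contractions $x,y,z\in X$. They are fixed by $T$ up to $O(\eta)$. The Kadison-Schwarz inequality gives $\norm{x^*\diamond x}\ge1-O(\eta)$ if $\norm x=1$. Approximate associativity follows from \eqref{eq:triple} and its adjoint. It remains to prove \eqref{eq:triple}.

Let $T=V^*\pi(\cdot)V$ be a Stinespring representation and $D(x):=\pi(x)V-VT(x)$. Then $a_x:=|D(x)|^2=T(x^*x)-|T(x)|^2$ satisfies $0\le a_x\le1$ and $T(a_x)=O(\eta)$. For $a:=a_{y^*}$ we have
\[
 T(xax^*)=\bigl|\pi(a^{1/2})\bigl(VT(x^*)+D(x^*)\bigr)\bigr|^2\le2\,T(x)T(a)T(x)^*+2a_{x^*}.
\]
Applying $T$ once more, we get $T(xax^*)=O(\eta)$. Next,
\[
 T(xyz)-T(xy)T(z)=D(x^*)^*\pi(y)D(z)+T(x)D(y^*)^*D(z).
\]
Both summands have the form $B_1^*B_2$ with all $B_i^*B_j\in\cA$ and $T(|B_i|^2)=O(\eta)$. By 2-positivity, $T$ maps both to $O(\eta)$. Hence $T(xyz)=T(T(xy)T(z))+O(\eta)$, which is \eqref{eq:triple}.
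\end{proof}

\section{Recurrence in Approximate Algebras}\label{sec:recovery}

Fix $\eps_\nu$-algebras $X_\nu$ with $\eps_\nu\to0$ and a free ultrafilter on $\mathbb N$, to which ``almost all $\nu$'' refers. A \emph{size} is a sequence $k=(k_\nu)$ of positive integers, \emph{not necessarily bounded}. Let $\cM_{k,l}$ be the Banach space ultraproduct of the spaces $M_{k_\nu,l_\nu}(X_\nu)$. By the axioms, $\cM_{k,k}$ is a unital C$^*$-algebra, $\cM_{k,l}$ is a corner of $\cM_{k+l,k+l}$, and each amplification $x\mapsto x\otimes1$ is a unital *-homomorphism.

We write $\cM:=\cM_{1,1}$ and call the elements of $\cM_{k,1}$ \emph{columns of length $k$}. The column notation and \eqref{eq:tele} carry over, with $\Theta_d(a)=d^*(a\otimes1)d$. Contractions have representing sequences of contractions.

In a von Neumann algebra the main result of this section, Proposition~\ref{prop:rec}, could be proved with central supports. Here these are not available, and we use an induction on the length in which the error corrects itself.

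\begin{defn}
A size $k$ is \emph{good} if for every $a\in\cM$ with $0\le a\le1$ and every contractive column $c$ of length $k$ with $ca=c$ there is a contractive column $d$, of any length, with
\[
 \norm{\Theta_c(1-\Theta_d(a))}\le\tfrac14 .
\]
\end{defn}

The size $1$ is good: for $d=c^*$ we have $\Theta_c(1-\Theta_d(a))=c^*c(1-c^*c)$.

\begin{lem}\label{lem:cover}
Let $k$ be good or the sum of two good sizes, and let $c$ be a contractive column of length $k$. Let $A\in\cM$ with $0\le A\le1$, let $0\le t<t'<1$, and let $h:[0,1]\to[0,1]$ be continuous and zero on $[0,t']$. For every $\gamma>0$ there are a column $b$ and $r\in\cM$ with
\[
 b^*b+r^*r=1,\qquad \Theta_b(A)\ge t\,b^*b,\qquad \norm{r\cdot c\,h(A)}\le\gamma .
\]
\end{lem}

\begin{proof}
Call a pair $(b,r)$ \emph{admissible} if it has the first two properties. If $(b,r)$ and $(b',r')$ are admissible, then so is their composite, which consists of the stacked column $\binom{b}{b'r}$ and the element $r'r$.

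Let $a:=g(A)$, where $g:[0,1]\to[0,1]$ is continuous, zero on $[0,t]$, and one on $[t',1]$. Suppose that $c'\ne0$ has good length and $c'a=c'$. Choose $d$ for $c'/\norm{c'}$ as in the definition, and put $b:=a^{1/2}\cdot d$ and $r:=(1-b^*b)^{1/2}$. This pair is admissible, and $\norm{r\cdot c'}\le\frac12\norm{c'}$.

The column $c\,h(A)$ consists of at most two blocks $c'$ of this kind. Left multiplication by a contraction preserves the relation $c'a=c'$ and does not increase norms. So we may halve the norms of the blocks in turn, as often as we like, and compose the resulting pairs.
\end{proof}

\begin{lem}\label{lem:good}
Every size is good.
\end{lem}

\begin{proof}
For an integer $n$ let $G_\nu(n)$ be the following statement about $X_\nu$, with products bracketed from the left. For every $a=a^*$ with $\norm{2a-1}\le1$ and every contractive column $c$ of length $n$, there is a contractive column $d$ with
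\[
 \norm{\Theta_c(1-\Theta_d(a))}\le\tfrac15+40\,\norm{c-ca}.
\]
Passing to representing sequences, we see:
\begin{enumerate}[label=(\roman*)]
\item If $G_\nu(k_\nu)$ holds for almost all $\nu$, then $k$ is good.
\end{enumerate}
We claim a partial converse:
\begin{enumerate}[label=(\roman*),resume]
\item If $k$ is the sum of two good sizes, then $G_\nu(k_\nu)$ holds for almost all $\nu$.
\end{enumerate}
Otherwise counterexamples $a_\nu,c_\nu$ define $a\in\cM$ with $0\le a\le1$ and a contractive column $c$ of length $k$. Apply Lemma~\ref{lem:cover} with $A=a$, $t=0.9$, $t'=0.95$, $\gamma=0.1$, and $h(s)=\max(0,20s-19)$. Then $0\le1-\Theta_b(a)\le r^*r+0.1$. Since $1-h(s)\le20(1-s)$, we have $\norm{c-c\,h(a)}\le20\norm{c-ca}$. Therefore
\[
 \norm{\Theta_c(1-\Theta_b(a))}\le0.11+40\,\norm{c-ca}.
\]
A contractive representing sequence of $b$ contradicts the choice of $a_\nu,c_\nu$. This proves (ii).

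Suppose that for almost all $\nu$ there is a least integer $\kappa_\nu\ge2$ for which $G_\nu(\kappa_\nu)$ fails. The size $\kappa-1$ is good, either because it equals $1$ almost always or by (i). Now (ii), applied to $\kappa=(\kappa-1)+1$, gives a contradiction. Hence, for almost all $\nu$, the statement $G_\nu(n)$ holds for all $n\ge2$, and (i) completes the proof.
\end{proof}

\begin{prop}\label{prop:rec}
Let $A\in\cM$ with $0\le A\le1$, let $c$ be an isometric column, and let $\gamma>0$. There is an isometric column $d$ with $\Theta_{d\cdot c}(A)\ge A-\gamma$.
\end{prop}

\begin{proof}
Fix $n\ge2$ and put $t_i:=1-i/n$. For $1\le i<n$ let $h_i:[0,1]\to[0,1]$ be continuous, zero on $[0,t_i+\frac1{2n}]$, and one on $[t_{i-1},1]$. Then $\frac1n\sum_ih_i(s)\ge s-\frac2n$.

Put $R_0:=1$. By Lemma~\ref{lem:good} we may apply Lemma~\ref{lem:cover} successively to the columns $R_{i-1}\cdot c$, with $t=t_i$ and $h=h_i$. We obtain pairs $(b_i,r_i)$ such that $R_i:=r_iR_{i-1}$ satisfies $\norm{R_i\cdot c\,h_i(A)}\le\frac1n$. Consequently,
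\[
 \Theta_c(|R_i|^2)\le(1-h_i(A))^2+\tfrac2n\le1-h_i(A)+\tfrac2n .
\]
The column $d$ obtained by stacking $b_1R_0,\dots,b_{n-1}R_{n-2},R_{n-1}$ is isometric, and
\[
 \Theta_d(A)\ge\sum_{i=1}^{n-1}t_i\bigl(|R_{i-1}|^2-|R_i|^2\bigr)=\frac1n\sum_{i=1}^{n-1}\bigl(1-|R_i|^2\bigr).
\]
Applying $\Theta_c$ gives $\Theta_{d\cdot c}(A)\ge A-\frac4n$.
\end{proof}

\section{Correcting the Product}\label{sec:rigid}

We keep the setting of the previous section. Complete contractions $\phi_\nu:X_\nu\to X_\nu$ induce contractions $\phi$ on all spaces $\cM_{k,l}$, compatible with blocks and amplifications. For a column $e$ we consider the Christensen-Sinclair average
\[
 \phi^e(y):=\phi(ye^*)e .
\]

\begin{lem}\label{lem:average}
Let $c$ be an isometric column, $y$ a matrix with $yc=0$, and $\gamma>0$. There is an isometric column $e$ with $\norm{\phi^e(y)c}\le\gamma$.
\end{lem}

\begin{proof}
We may assume $\norm y\le1$, so that $|y|^2\le1-cc^*$. Fix $L\in\mathbb N$. Starting with $f_0=1$ and $Z_0=0$, we construct isometric columns $f_j$ and matrices $Z_j$ with $|Z_j|^2\le1-f_jf_j^*$.

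Given these, $A_j:=|\phi(Z_j)f_j|^2$ lies between $0$ and $1$. Proposition~\ref{prop:rec} yields an isometric column $d_j$ with $\Theta_{d_j\cdot c}(A_j)\ge A_j-1/L$. Put
\[
 e_j:=f_j\cdot d_j,\qquad f_{j+1}:=e_j\cdot c,\qquad Z_{j+1}:=\begin{pmatrix}Z_j\otimes1\\ ye_j^*\end{pmatrix}.
\]
By \eqref{eq:tele} we have $|Z_{j+1}|^2\le1-f_{j+1}f_{j+1}^*$, as required. Moreover,
\[
 A_{j+1}=\Theta_{d_j\cdot c}(A_j)+|\phi^{e_j}(y)c|^2\ge A_j-\tfrac1L+|\phi^{e_j}(y)c|^2 .
\]
Summation gives $\sum_{j<L}|\phi^{e_j}(y)c|^2\le2$. Let $e$ be obtained by stacking the columns $L^{-1/2}e_j$ for $j<L$. Then $\phi^e=\frac1L\sum_j\phi^{e_j}$, so that $\norm{\phi^e(y)c}^2\le2/L$.
\end{proof}

An $n$-linear map $\sigma:X^n\to X$ extends to matrices by the rule of matrix multiplication. Its norm is the supremum of $\norm{\sigma(x_1,\dots,x_n)}$ over contractive matrices, and we call $\sigma$ an \emph{$n$-cochain} if this is finite. Cochains need not be weak* continuous. Although the product is not associative, we define $\partial$ by the Hochschild formulas
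\begin{align*}
 \partial\psi(x,y,z)&=x\psi(y,z)-\psi(xy,z)+\psi(x,yz)-\psi(x,y)z,\\
 \partial\sigma(x,y,z,t)&=x\sigma(y,z,t)-\sigma(xy,z,t)+\sigma(x,yz,t)-\sigma(x,y,zt)+\sigma(x,y,z)t .
\end{align*}

\begin{prop}\label{prop:cohom}
Let $X$ be an $\eps$-algebra with $\eps$ small. For every $3$-cochain $\sigma$ there is a $2$-cochain $\psi$ with
\[
 \norm\psi\le2\norm\sigma,\qquad \norm{\sigma-\partial\psi}\le\tfrac14\norm\sigma+\norm{\partial\sigma}.
\]
\end{prop}

\begin{proof}
Otherwise there are counterexamples $\sigma_\nu$ of norm one on $\eps_\nu$-algebras $X_\nu$ with $\eps_\nu\to0$. The $2$-cochains of norm at most $2$ form a compact set. On it, each triple of contractive matrices imposes a closed condition. So finitely many triples already exclude every $\psi$. Taking their direct sum, we find contractions $x_\nu,y_\nu,z_\nu\in M_{k_\nu}(X_\nu)$ with
\begin{equation}\label{eq:bad}
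 \norm{(\sigma_\nu-\partial\psi)(x_\nu,y_\nu,z_\nu)}>\tfrac14+\norm{\partial\sigma_\nu}\qquad\text{whenever }\norm\psi\le2 .
\end{equation}
We work in the limit of the algebras $M_{k_\nu}(X_\nu)$, with $\phi_\nu(g):=\sigma_\nu(x_\nu,y_\nu,g)$, and suppress $\nu$.

Let $E_{ab}$ be the scalar matrix units, and let $U$ be the isometric column over $M_k(X)$ with entries $k^{-1/2}E_{ab}$. The isometric column $c$ obtained by stacking $1$, $U$, $z$, $(1-z^*z)^{1/2}$ and dividing by $\sqrt3$ is annihilated by the three rows
\[
 (1,-U^*,0,0),\qquad (z,-zU^*,0,0),\qquad (z,0,-1,0).
\]
Note that $\phi^e(gU^*)U=\phi^{e\cdot U}(g)$. Lemma~\ref{lem:average} therefore yields an isometric column $e$ for which
\[
 \phi^e(1)-\phi^{e\cdot U}(1),\qquad \phi^e(z)-\phi^{e\cdot U}(z),\qquad \phi^e(z)-\phi^e(1)z
\]
all have norm at most $\frac1{20}$. Hence $\norm{\phi^{e\cdot U}(z)-\phi^{e\cdot U}(1)z}\le\frac3{20}$.

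The purpose of $U$ is to return from $M_k(X)$ to $X$. Let $m$ be the row over $X$ with entries $k^{-1/2}(e_\alpha)_{ia}^*$, indexed by $(\alpha,i,a)$. Then $mm^*$ is the normalized partial trace of $e^*e$. So $mm^*=1$ and $\norm m=1$ in the limit. Since $\phi(gE_{bi})=\phi(g)E_{bi}$, expanding the matrices $e_\alpha$ gives
\[
 \phi^{e\cdot U}(g)=\frac1k\sum_{\alpha,a,b}\phi(gE_{ba}e_\alpha^*)e_\alpha E_{ab}=\sigma(x,y,gm)m^*,
\]
where $m$ stands for $1_k\otimes m$. Define $\psi(s,t):=-\sigma(s,t,m)m^*$ for $s,t\in X$. This is a $2$-cochain of norm at most $2$ for almost all $\nu$. Multiplying the formula for $\partial\sigma(x,y,z,m)$ by $m^*$, we obtain in the limit
\[
 (\sigma-\partial\psi)(x,y,z)=\partial\sigma(x,y,z,m)m^*+\phi^{e\cdot U}(z)-\phi^{e\cdot U}(1)z .
\]
The norm of this is at most $\lim\norm{\partial\sigma_\nu}+\frac3{20}$, contrary to \eqref{eq:bad}.
\end{proof}

For finite dimensional $X$ the next theorem is due to Kitaev \cite[Thm.\,10.5]{kit}.

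\begin{thm}\label{thm:rigid}
Let $X$ be an $\eps$-algebra with $\eps$ small. There are a von Neumann algebra $\cN$ and a unital hermitian linear weak* homeomorphism $v:\cN\to X$ such that $\norm v,\norm{v^{-1}}\le1+O(\eps)$ and
\[
 v(xy)=v(x)v(y)+O(\eps)
\]
for all contractive matrices $x,y$ over $\cN$.
\end{thm}

\begin{proof}
\emph{Step 1: an associative product.} For a $2$-cochain $\mu$ let
\[
 \sigma_\mu(x,y,z):=\mu(\mu(x,y),z)-\mu(x,\mu(y,z)),
\]
and let $\partial_\mu$ be the coboundary formed with the product $\mu$. Direct expansion gives
\[
 \partial_\mu\sigma_\mu=0,\qquad \sigma_{\mu+\psi}=\sigma_\mu-\partial_\mu\psi+\sigma_\psi .
\]
Put $\sigma^\dagger(x_1,\dots,x_n):=\sigma(x_n^*,\dots,x_1^*)^*$, and let $\mu_0$ be the given product. Suppose that $\mu=\mu^\dagger$, $\norm{\mu-\mu_0}\le4\eps$, and $\theta:=\norm{\sigma_\mu}\le\eps$. Then $\norm{\partial\sigma_\mu}\le20\eps\theta$. Choose $\psi$ for $\sigma_\mu$ by Proposition~\ref{prop:cohom}. Since $\sigma_\mu^\dagger=-\sigma_\mu$ and $(\partial\psi)^\dagger=-\partial(\psi^\dagger)$, we may replace $\psi$ by $\frac12(\psi+\psi^\dagger)$. We get $\norm\psi\le2\theta$ and
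\[
 \norm{\sigma_{\mu+\psi}}\le\bigl(\tfrac14+20\eps+32\eps+8\theta\bigr)\theta\le\tfrac12\theta .
\]
Starting from $\mu_0$, the corrections have total norm at most $4\eps$. So the iteration can be continued, and it converges to an associative product $\circ=\mu_0+O(\eps)$ compatible with the involution. Left and right $\circ$-multiplication by $1$ are $\id+O(\eps)$, hence invertible. It follows that $\circ$ has a unit, which equals $1+O(\eps)$.

\emph{Step 2: a C$^*$-norm.} Each $(M_k(X),\circ)$ is a Banach *-algebra after rescaling the norm, and $\norm{x^*\circ x}=(1+O(\eps))\norm x^2$. For self-adjoint $h$, repeated squaring gives $r(h)=(1+O(\eps))\norm h$. The same identity shows that the unitaries $\exp(ith)$, $t\in\mathbb R$, are uniformly bounded, so $h$ has real spectrum. By \ref{F:ptak}, $r(x^*\circ x)^{1/2}$ is a C$^*$-norm, and it equals $(1+O(\eps))\norm x$. Thus $\cN_0:=(X,\circ)$ is a C$^*$-algebra. The identity map $\iota:\cN_0\to X$ and its inverse have norm $1+O(\eps)$.

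\emph{Step 3: normality.} Extend $\iota$ to a weak* continuous hermitian map $q:\cN_0^{**}\to X$ of the same norm. As $\mu_0$ is separately weak* continuous, $q(ab)=q(a)q(b)+O(\eps)$ for contractive matrices $a,b$. In particular, for a projection $p$ we have $\norm{q(p)}^2=\norm{q(p)}+O(\eps)$. So $\norm{q(p)}$ is either $O(\eps)$ or $1+O(\eps)$; in the first case we call $p$ \emph{negligible}.

By this dichotomy, sums of two orthogonal negligible projections and limits of increasing nets of them are negligible. Let $z$ be a maximal negligible projection. Then $q(az)=O(\eps)$ for all contractive matrices $a$. If $z$ were not central, there would be a partial isometry $u=uz$ with $0\ne uu^*\le1-z$. Then $uu^*$ would be negligible, contrary to maximality. So $\cN:=(1-z)\cN_0^{**}$ is a von Neumann algebra without non-zero negligible projections.

The map $v:=q|_\cN$ is injective. Indeed, if $a\in\cN$ has norm one, the non-zero projection $p=\chi_{[1/4,1]}(a^*a)$ equals $ba$ with $\norm b\le2$, so $q(a)=0$ would make $p$ negligible. The *-homomorphism $j:\cN_0\to\cN$, $a\mapsto(1-z)a$, satisfies $vj=\iota+O(\eps)$. Hence $vj$ is bijective, and so are $v$ and $j$. Now $v=\iota j^{-1}+O(\eps)$ is a weak* continuous bijection, thus a weak* homeomorphism, and it satisfies the stated estimates. Adding $\omega(\cdot)(1-v(1))$, with a normal state $\omega$, makes it unital.
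\end{proof}

\section{Correcting Positivity}\label{sec:pos}

An almost completely positive map into $\cB(H)$ is close to a completely positive one, by \ref{F:witt}. For maps into a general von Neumann algebra this argument leaves the algebra, and we have to average once more. As $\cN$ is now a genuine von Neumann algebra, states can be recovered exactly, in the spirit of \cite{petz}.

\begin{lem}\label{lem:exact}
Let $\omega$ be a normal state on $M_k(\cN)$ with support $s$, and let $L\in\mathbb N$. There are isometric columns $e_1,\dots,e_L$ over $\cN$ of lengths $l_j$, a normal state $\Omega$ on some $M_K(\cN)$, and maps $\iota_j:M_{kl_j}(\cN)\to M_K(\cN)$ induced by *-homomorphisms $M_{kl_j}\to M_K$, not necessarily unital, such that
\[
 \Omega(\iota_j(b))=\omega(e_j^*be_j)\quad\text{for all }b,\qquad\quad \sum_{j=1}^L\iota_j\bigl(e_j(1-s)e_j^*\bigr)\le1 .
\]
\end{lem}

\begin{proof}
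Let $\cN$ act in standard form. Given finitely many vectors $\xi_i$, let $\xi$ be the vector in the positive cone representing $\sum_i\omega_{J\xi_i}$. Then $\norm{t\xi}^2=\sum_i\norm{t\xi_i}^2$ for $t\in\cN'$. So $t\xi\mapsto(t\xi_i)_i$ defines a partial isometry $c'$, which is a column over $\cN$. Appending the entry $1-c'^*c'$, we obtain an isometric column $c$ with $c\xi=(\xi_i)_i\oplus0$.

Apply this to $k^2$ vectors $\xi_i$ that represent $\omega$ in the representation $b\mapsto b\otimes1_k$. With $\iota(b):=(b\otimes1_k)\oplus0$ we get
\[
 \omega(b)=\omega_\xi(c^*\iota(b)c),\qquad \iota(1-s)\le1-cc^* .
\]
The same construction, applied to the vectors $J\xi_i$, gives an isometric column $d$. Its base vector represents $\sum_i\omega_{\xi_i}=\omega_\xi\Theta_c$. Hence $\omega_\xi\Theta_{d\cdot c}=\sum_i\omega_{J\xi_i}=\omega_\xi$.

Put $f_0:=1$, $e_j:=f_{j-1}\cdot d$, and $f_j:=e_j\cdot c$. Let $\Omega(b):=\omega_\xi(f_L^*bf_L)$ and $\iota_j(b):=(\id_{l_j}\otimes\iota)(b)\otimes1$, where the last factor refers to the decomposition $f_L=f_j\cdot f_{L-j}$. The first assertion follows from $\omega_\xi\Theta_{f_{L-j}}=\omega_\xi$. By \eqref{eq:tele}, the $j$th summand in the second is at most $f_{j-1}f_{j-1}^*\otimes1-f_jf_j^*\otimes1$, and these bounds telescope.
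\end{proof}

The following consequence is a two-sided form of the averaging theorem of \cite{cs}.

\begin{lem}\label{lem:cs}
Let $S:\cN\to\cN$ be hermitian and completely bounded, and put $S^{[e]}(x):=e^*S(exe^*)e$. The closed convex hull of the maps $S^{[e]}$, with $e$ an isometric column, contains a map $x\mapsto zx$ with $z$ self-adjoint and central.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_n\in\cN$ and let $\varphi$ be a normal state. Let $\zeta$ be the column $(1,x_1,\dots,x_n)$, and let $\omega$ be the state on $M_{n+1}(\cN)$ proportional to $\varphi(\zeta^*(\cdot)\zeta)$. Let $y$ be the square matrix with rows $(x_i,0,\dots,-1,\dots,0)$, where $-1$ is in the position of $x_i$ in $\zeta$, and one zero row. Then $y\zeta=0$, so $|y|^2\le\norm y^2(1-s)$. Lemma~\ref{lem:exact} gives
\[
 \sum_{j=1}^L\omega\bigl(|S^{[e_j]}(y)|^2\bigr)\le\Omega\Bigl(\sum_{j=1}^L\bigl|S(\iota_j(e_jye_j^*))\bigr|^2\Bigr)\le\norm S^2\norm y^2 ,
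\]
because the column formed by the matrices $\iota_j(e_jye_j^*)$ has norm at most $\norm y$. Hence $S_L:=\frac1L\sum_jS^{[e_j]}$ satisfies
\[
 \sum_i\varphi\bigl(|S_L(x_i)-S_L(1)x_i|^2\bigr)\longrightarrow0\qquad(L\to\infty).
\]
Finitely many states can be treated together by taking their mean. By compactness the hull contains a map $x\mapsto zx$. This map is hermitian, so $z$ is self-adjoint and central.
\end{proof}

\begin{lem}\label{lem:pert}
Let $\cA\subseteq\cB(H)$, and let $\varphi$ and $\Phi$ be positive normal functionals on $\cA$ and $\cB(H)$ with $\norm{\varphi-\Phi|_\cA}\le\delta$. If $b=b^*\in\cA$ and $0\le m\in\cB(H)$ satisfy $b+m\ge0$, then
\[
 -\varphi(b)\le2\Phi(m)+3\delta\norm m .
\]
\end{lem}

\begin{proof}
Represent $\Phi$ by $\Xi\in H\otimes\ell^2$. By \ref{F:std}, $\Phi|_\cA$ and $\varphi$ have standard vectors $\xi,\xi'$ with $\norm{\xi-\xi'}^2\le\delta$. Let $t$ be the $\cA$-linear partial isometry with initial space $\overline{\cA\xi}$ and $t\xi=\Xi$. Put $\zeta:=(1-t^*t)\xi'$. Then $\norm\zeta^2\le\delta$ and $\norm{t\xi'-\Xi}^2\le\delta$. Since $b\ge-m\ge-\norm m$,
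\[
 -\varphi(b)=-\skal{bt\xi'}{t\xi'}-\skal{b\zeta}{\zeta}\le\norm{m^{1/2}t\xi'}^2+\delta\norm m\le2\Phi(m)+3\delta\norm m .\qedhere
\]
\end{proof}

\begin{defn}
An \emph{$\eta$-model} of $\cN$ consists of a Markov operator $T$ on a von Neumann algebra $\cA$ and normal unital hermitian maps $v:\cN\to\cA$ and $w:\cA\to\cN$ such that
\[
 wv=\id,\qquad \norm v,\norm w\le1+\eta,\qquad \norm{vw-T}\le\eta,
\]
and $\norm{T(v(x)v(y)v(z))-v(xyz)}\le\eta$ for all contractive matrices $x,y,z$ over $\cN$.
\end{defn}

\begin{prop}\label{prop:pos}
Let $(\cA_i,T_i,v_i,w_i)$, $i=1,2$, be $\eta$-models of $\cN$ with $\eta$ small. There is a Markov operator $\cA_1\to\cA_2$ of the form $v_2w_1+O(\eta)$.
\end{prop}

\begin{proof}
Put $u_0:=v_2w_1$. If $\eta=0$, this is a normal unital complete contraction and we are done, so let $\eta>0$. For a completely bounded hermitian $u:\cA_1\to\cA_2$ let $\beta(u)$ be the least $\beta\ge0$ such that $u(a)\ge-\beta$ for all matrices $a$ with $0\le a\le1$. The function $\beta$ is convex and lower semicontinuous, and it vanishes exactly on completely positive maps. Composition with completely positive maps multiplies it by at most their norms.

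For an isometric column $e$ over $\cN$ consider the normal completely positive maps
\[
 F_e(a):=T_1\bigl(v_1(e)T_1(a)v_1(e)^*\bigr),\qquad G_e(b):=T_2\bigl(v_2(e)^*T_2(b)v_2(e)\bigr).
\]
By the definition of a model, uniformly in $e$,
\begin{equation}\label{eq:FG}
 F_e=v_1\bigl(e\,w_1(\cdot)\,e^*\bigr)+O(\eta),\qquad G_e=v_2\bigl(e^*w_2(\cdot)\,e\bigr)+O(\eta).
\end{equation}
Let $\cK(u)$ be the closed convex hull of the maps $u_e:=G_euF_e$. For $\norm u\le2$, \eqref{eq:FG} gives
\begin{equation}\label{eq:ue}
 u_e=v_2S^{[e]}w_1+O(\eta),\qquad\text{where } S:=w_2uv_1 .
\end{equation}

\emph{Step 1. There is a universal $C_0$ with the following property. If $u$ is hermitian and $\norm{u-u_0}\le\sqrt\eta$, then some unital hermitian $u'$ satisfies $\norm{u'-u_0}\le C_0\eta$ and $\beta(u')\le2\beta(u)$.}

Here $S=\id+O(\sqrt\eta)$. By Lemma~\ref{lem:cs} and \eqref{eq:ue}, $\cK(u)$ contains a map
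\[
 \tilde u=v_2(z\,w_1(\cdot))+O(\eta)
\]
with $z=1+O(\sqrt\eta)$ self-adjoint and central. Put $h:=\tilde u(1)=1+v_2(z-1)+O(\eta)$. Expansion to first order gives $h^{-1/2}=v_2(z^{-1/2})+O(\eta)$. Therefore $u':=T_2(h^{-1/2}\tilde u(\cdot)h^{-1/2})$ is unital and equals $u_0+O(\eta)$. Also $\beta(u')\le(1+O(\sqrt\eta))\beta(u)$.

\emph{Step 2. If $u$ is unital and hermitian with $\norm{u-u_0}\le C_0\eta$, then some $\tilde u\in\cK(u)$ satisfies $\beta(\tilde u)\le\frac14\beta(u)$.}

Write $\beta:=\beta(u)$ and let $\cA_2\subseteq\cB(H)$. As $u$ is unital and hermitian, $\norm u\le1+2\beta$. With $\psi$ from \ref{F:witt}, the map $u_-:=\frac12(\psi-u)$ into $\cB(H)$ is completely positive, so is $u+u_-$, and $\norm{u_-}\le\beta$.

Let $a\in M_k(\cA_1)$ with $0\le a\le1$, and let $\varphi$ be a normal state on $M_k(\cA_2)$. The functionals $\tilde u\mapsto\varphi(\tilde u(a))$ are continuous, and they form a convex set, as direct sums show. By the minimax theorem it suffices to find, for the given $a$ and $\varphi$, a column $e$ with $\varphi(u_e(a))\ge-\beta/4$.

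Choose $x\in M_k(\cN)$ with $0\le x\le1$ and a normal state $\omega_0$ on $M_k(\cN)$ such that $w_1(a)=x+O(\eta)$ and $\varphi v_2=\omega_0+O(\eta)$. By \eqref{eq:ue}, $\varphi(u_e(a))=\omega_0(x)+O(\eta)$ for all $e$. So either $e=1$ will do, or $\omega_0(x)=O(\eta)$. In the second case put
\[
 p:=\chi_{[0,\sqrt\eta]}(x),\qquad x':=x(1-p),\qquad \omega:=\omega_0(p(\cdot)p)/\omega_0(p).
\]
Then $\omega_0(1-p)=O(\sqrt\eta)$, whence $\omega=\omega_0+O(\eta^{1/4})$. Moreover $x'=x+O(\sqrt\eta)$ and $0\le x'\le1-s$, where $s$ is the support of $\omega$.

Apply Lemma~\ref{lem:exact} to $\omega$ with $L=16$. The maps $\iota_j$ make sense over any algebra and commute with maps applied entrywise. The hermitian functional $\Omega w_2$ is unital, of norm $1+O(\eta)$. So there is a normal state $\Phi$ on $M_K(\cB(H))$ whose restriction to $M_K(\cA_2)$ is $\Omega w_2+O(\eta)$. Put $g_j:=F_{e_j}(a)\ge0$ and $\varphi_j:=\varphi G_{e_j}$. By \eqref{eq:FG} and Lemma~\ref{lem:exact},
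\[
 \Bigl\lVert\sum_j\iota_j(g_j)\Bigr\rVert\le1+O(\sqrt\eta),\qquad \varphi_j=\Phi\iota_j+O(\eta^{1/4})\ \text{ on }M_{kl_j}(\cA_2).
\]
We apply Lemma~\ref{lem:pert} with $b=u(g_j)$ and $m=u_-(g_j)$, and sum over $j$:
\[
 -\sum_{j=1}^{16}\varphi(u_{e_j}(a))\le2\,\Phi\Bigl(u_-\Bigl(\sum_j\iota_j(g_j)\Bigr)\Bigr)+O(\eta^{1/4})\beta\le4\beta .
\]
One of the sixteen columns $e_j$ is therefore as required.

\emph{Step 3.} Let $u$ minimize $\beta$ on the non-empty compact set of unital hermitian maps within $C_0\eta$ of $u_0$. By \eqref{eq:ue}, the map $\tilde u$ of Step~2 equals $u_0+O(\eta)$, so Step~1 applies to it. This gives $\beta(u)\le\frac12\beta(u)$, and $u$ is completely positive. By \ref{F:normal}, its singular part $u_s$ is $O(\eta)$. Replacing $u_s$ by $\omega(\cdot)u_s(1)$, with a normal state $\omega$, yields the desired Markov operator.
\end{proof}

\section{Almost Idempotent Markov Operators}\label{sec:main}

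\begin{thm}[\textbf{Stable structure theorem}]\label{thm:main}
There are universal constants $C<\infty$ and $\delta_0>0$ with the following properties. Let $T$ be a Markov operator on a von Neumann algebra $\cA$, and let $\eta:=\norm{T^2-T}$.
\begin{enumerate}[label=(\alph*)]
\item There are a von Neumann algebra $\cN$ and Markov operators $\Delta:\cN\to\cA$ and $\Upsilon:\cA\to\cN$ such that
\[
 \norm{\Delta\Upsilon-T}\le C\eta,\qquad \norm{\Upsilon\Delta-\id_\cN}\le C\eta,
\]
and $\norm{T(\Delta(x)\Delta(y))-\Delta(xy)}\le C\eta$ for all contractive matrices $x,y$ over $\cN$.
\item Conversely, if Markov operators $\Delta,\Upsilon$ satisfy $\norm{\Delta\Upsilon-T}\le\delta$ and $\norm{\Upsilon\Delta-\id}\le\delta$, then $\eta\le4\delta$.
\item Any two factorizations as in (b) with $\delta\le\delta_0$ pass through *-isomorphic von Neumann algebras.
\end{enumerate}
\end{thm}

\begin{proof}
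(a) If $\eta$ is not small, take $\cN=\cA$, $\Delta=\id$, and $\Upsilon=T$. Otherwise let $P$ and $X$ be as in Proposition~\ref{prop:ce}, and let $v:\cN\to X\subseteq\cA$ be given by Theorem~\ref{thm:rigid}. Put $w:=v^{-1}P$. By \eqref{eq:triple}, $(\cA,T,v,w)$ is an $O(\eta)$-model of $\cN$, and so is $(\cN,\id,\id,\id)$. Proposition~\ref{prop:pos}, applied to these two models in both orders, yields Markov operators $\Delta=v+O(\eta)$ and $\Upsilon=w+O(\eta)$. The three estimates hold for $v$ and $w$, hence for $\Delta$ and $\Upsilon$.

(b) We have $\norm{T^2-(\Delta\Upsilon)^2}\le2\delta$ and $\norm{(\Delta\Upsilon)^2-\Delta\Upsilon}\le\delta$.

(c) Let $\Delta',\Upsilon'$ be a second factorization. Both products of the complete contractions $\Upsilon'\Delta$ and $\Upsilon\Delta'$ lie within $4\delta$ of the identity. So $u:=\Upsilon'\Delta$ is bijective with $\norm u\norm{u^{-1}}\le(1-4\delta)^{-1}$. By a theorem of Ricard and Roydor \cite{rr}, two von Neumann algebras are *-isomorphic as soon as there is a linear bijection $u$ between them with $\norm u\norm{u^{-1}}$ below a universal constant greater than $1$.
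\end{proof}

By the counterexample in \cite{llr}, $T$ need not be close to an idempotent Markov operator on $\cA$ itself. After enlarging the algebra, however, exact idempotency can be achieved with no restriction on the rank.

\begin{cor}\label{cor:corner}
Let $\eta=\norm{T^2-T}$ be small. Then $\cA$ is a corner $p\hat\cA p$ of a von Neumann algebra $\hat\cA$ which carries a normal conditional expectation $Q$ onto a copy of $\cN$, such that
\[
 Q(p)=1+O(\eta),\qquad pQ(\cdot)p=T+O(\sqrt\eta)\ \text{ on }\cA .
\]
\end{cor}

\begin{proof}
Let $\Delta=V^*\pi(\cdot)V$ be the minimal Stinespring representation, and let $\hat\cA$ be generated by $\pi(\cN)$ and $V\cA V^*$. Then $V^*\hat\cA V=\cA$, and we identify $\cA$ with $p\hat\cA p$ for $p:=VV^*$. The Markov operator $R:=\Upsilon(V^*(\cdot)V)$ on $\hat\cA$ satisfies $S:=R\pi=\id+O(\eta)$. In particular, $\pi$ is injective.

For an isometric column $e$ put $R_e(b):=e^*R(\pi(e)b\pi(e)^*)e$, so that $R_e\pi=S^{[e]}$. We have $S(ee^*)-S(e)S(e)^*=O(\eta)$. The Schwarz inequality
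\[
 \norm{R(bx)-R(b)R(x)}\le\norm b\,\norm{R(x^*x)-R(x)^*R(x)}^{1/2},
\]
used with $x=\pi(e)^*$, and its adjoint give $R_e=R+O(\sqrt\eta)$. Moreover,
\[
 0\le R_e(1-p)=e^*\Upsilon\bigl(\Delta(ee^*)-\Delta(e)\Delta(e)^*\bigr)e\le e^*\bigl(S(ee^*)-S(e)S(e)^*\bigr)e=O(\eta).
\]
By Lemma~\ref{lem:cs}, the closed convex hull of the $R_e$ contains a map $R'$ with $R'\pi(x)=zx$, where $z=1+O(\eta)$ is central. Then $z^{-1}R'$ is a unital completely positive left inverse of $\pi$, hence an $\cN$-bimodule map. So is its normal part $R''$, and $R''=R+O(\sqrt\eta)$ by \ref{F:normal}. The element $R''(1)$ is central and invertible. Thus $Q:=\pi(R''(1)^{-1}R''(\cdot))$ is a normal conditional expectation with $Q(1-p)=O(\eta)$. Finally,
\[
 V^*Q(V(\cdot)V^*)V=\Delta\Upsilon+O(\sqrt\eta)=T+O(\sqrt\eta).\qedhere
\]
\end{proof}

\begin{rem}
For $\cA=\cB(H)$ the algebra $\hat\cA$ is the algebra of all bounded operators on the Stinespring space. The range of a normal conditional expectation on such an algebra is atomic \cite{tom}. Hence $\cN$ is then a direct sum of type I factors, as in finite dimensions.
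\end{rem}

\begin{rem}
The threshold in Proposition~\ref{prop:cohom} comes from an ultraproduct argument, so we obtain no numerical value for $C$. The proofs use matrix norms throughout. They do not decide whether Kitaev's theorem on $\eps$-C$^*$-algebras without matrix norms \cite[Thm.\,2.3]{kit} has an infinite dimensional analogue.
\end{rem}

\end{document}
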